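\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[breaklinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathrm{E}}
\newcommand{\Ep}{\mathrm{E}_{\mathrm{pr}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\all}{\mathrm{All}}
\newcommand{\ent}{\mathrm{ent}}
\allowdisplaybreaks

\title{\Large A Factor-Two Barrier for Estimating Matching Size\\ from Random Order Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove polynomial lower bounds for constant-factor estimation in random order graph streams, and they hold even with polynomially many passes. For every $\varepsilon>0$ there is $\delta>0$ such that an algorithm with $p$ passes and $S$ bits of memory needs $pS\ge n^{\delta}$ to approximate
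\begin{itemize}
\item the size of a maximum matching, or of a minimum vertex cover, of a bipartite graph within a factor of $2-\varepsilon$,
\item the size of a maximum independent set of a bipartite graph within a factor of $4/3-\varepsilon$.
\end{itemize}
Earlier lower bounds did not exclude, for any fixed $\varepsilon$, a one-pass $(1+\varepsilon)$-approximation of the matching size in polylogarithmic space. Our main tool shows that the acceptance probability of a small-space algorithm on a planted random stream is close to a low-degree polynomial in the noise rate.
\end{abstract}

\section{Introduction}

A graph streaming algorithm with polylogarithmic memory can keep track of only a few vertices at a time. If an adversary orders the edges, few parameters can be estimated in this way. If the edges arrive in uniformly random order, the algorithm can explore small neighborhoods, and much more becomes possible.

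Monemizadeh, Muthukrishnan, Peng and Sohler~\cite{MMPS17} showed that constant-query algorithms for bounded degree graphs can be simulated in one random order pass with a constant number of words. In particular, the size of a maximum matching of such a graph can be estimated within $\pm\varepsilon n$. Peng and Sohler~\cite{PS18} removed the degree bound for the number of connected components and the weight of a minimum spanning tree. For problems such as maximum independent set, their method covers planar graphs and other classes of bounded average degree. This leaves the question of whether such accurate estimates are possible once the average degree is large.

The main test case for this question is the size of a maximum matching. Kapralov, Khanna and Sudan~\cite{KKS14} approximated it within a polylogarithmic factor in polylogarithmic space. Kapralov, Mitrovi\'c, Norouzi-Fard and Tardos~\cite{KMNT20} improved the factor to $O(\log^2 n)$, and Farhadi, Hajiaghayi and Monemizadeh~\cite{FHM26a} recently reached a constant factor with $O(\log^2 n)$ bits. On the negative side, Assadi and Sundaresan~\cite{AS23} proved that the space of a $(1+\varepsilon)$-approximation must grow exponentially in $1/\varepsilon$. For fixed $\varepsilon$ that bound is a constant. As far as we know, nothing in the literature rules out an arbitrarily good constant factor in one pass and polylogarithmic space.

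In this paper we rule out every constant factor below $2$, the factor achieved by a maximal matching. The lower bound continues to hold if the algorithm may read the stream $n^{o(1)}$ times.

\subsection{Our Results}

An \emph{$\alpha$-approximation} of a quantity $M$ is a number in $[M/\alpha,M]$. All algorithms are required to succeed with probability at least $2/3$.

\begin{theorem}\label{thm:main}
For every $0<\varepsilon<1$ there is $\delta>0$ such that the following holds for all large $n$. Suppose that an algorithm makes $p$ passes over a random order stream, uses $S$ bits of memory, and $(2-\varepsilon)$-approximates the size of a maximum matching in bipartite graphs with $n$ vertices on each side. Then $pS\ge n^{\delta}$. The same holds for the size of a minimum vertex cover.
\end{theorem}

The proof gives $\delta=2^{-\mathrm{poly}(1/\varepsilon)}$. The matching sizes in the hard instances differ by $\Omega(n)$, so an extra additive error of $o(n)$ does not help. We do not prove a matching upper bound here.

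Our second result should be compared with the constant-space $(1+\varepsilon)$-approximation for independent sets in planar graphs from~\cite{PS18}.

\begin{theorem}\label{thm:mis}
For every $0<\varepsilon<1/3$ there is $\delta>0$ such that, in the setting of Theorem~\ref{thm:main}, a $(4/3-\varepsilon)$-approximation of the size of a maximum independent set requires $pS\ge n^\delta$.
\end{theorem}

Both results follow from Theorem~\ref{thm:noise}, which does not mention matchings. It concerns a stream of noisy measurements of hidden vertex labels, interleaved with rare items that reveal labels outright. It says that a small-space algorithm cannot notice a slight increase of the noise.

\subsection{Our Techniques}

In the hard instances every vertex has a hidden label with $P$ coordinates, and the edges come in $P$ \emph{tiers} of rapidly decreasing density. An edge of tier $j$ ties together the labels of its endpoints in the coordinates $j,\dots,P$. These ties force a small vertex cover. In a second instance, a tiny fraction of each tier ignores the ties, and these noisy edges nearly double the maximum matching. To recognize a noisy edge of tier $j$, an algorithm needs information on the coordinates $j,\dots,P$. Only the sparser tiers supply it, so every such test occupies the memory for a long time.

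There are two obstacles to making this rigorous.
\begin{enumerate}[label=(\alph*)]
\item The usual reduction cuts the stream into pieces and gives them to communicating players. If the pieces are long, one player sees a noisy edge together with the sparse edges that expose it. If they are short, the total communication suffices for many tests. The proof therefore has to use that a streaming algorithm \emph{forgets}.
\item The algorithm does learn a lot about the labels. It can follow long paths and compute sketches of the degree sequence. We cannot hope to show that its memory is nearly independent of the labels.
\end{enumerate}

To deal with (a), we organize the stream into a hierarchy of windows. In each window we single out a few \emph{kept} items, chosen among those kept in its subwindows. All other items are so well spread, given the memory states at the two ends of the window, that their factors can be deleted from the likelihood. Since the kept sets are nested, only a few vertices are being followed at any time. This implies that the kept items form a graph with few cycles, even after all vertices with revealed labels are identified.

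To deal with (b), we do not describe what the algorithm learns. We only bound the \emph{degree} of its acceptance probability as a function of the noise rate. On a graph with few cycles, correlations decay along paths, so terms of high degree are negligible. A bounded polynomial of low degree has a small derivative, which gives the result. Every error in this argument is either multiplicative or exponentially small. For this reason the proof also handles many passes.

\subsection{Comparison to \cite{AJX26} and \cite{BRR23}}

Assadi, Jiang and Xiang~\cite{AJX26} showed that a one-pass semi-streaming algorithm cannot \emph{find} a matching within a factor better than $2$ in \emph{adversarial} order. Our labels are adapted from their construction. The gambler's ruin walks, the reflection, the pairing of walks by their maxima and the random delays are their ideas. Their lower bound does not transfer to our setting. Indeed, in random order a near-optimal matching can be found in semi-streaming space~\cite{FHM26b}.

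Behnezhad, Roghani and Rubinstein~\cite{BRR23} proved a superlinear \emph{query} lower bound for estimating the matching size within a factor better than $3/2$. They hide a matching among denser edges. They also observe that a long random walk would detect it, and they prevent this by correlation decay. We use both ideas. The new part of this paper is Theorem~\ref{thm:noise}, which applies to arbitrary streaming algorithms, together with an instance to which it can be applied tier by tier.

\subsection{Other Related Work}

Further simulations of local algorithms in random order streams appear in~\cite{CFPS20,KKP22}. Random order lower bounds are known for connectivity~\cite{CCM08}, maximum cut~\cite{KKS15} and component counting~\cite{AS23}; see also~\cite{CKKP22}. In adversarial order, one-pass lower bounds for matching size are given in~\cite{AKL17}, and a $(1+\varepsilon)$-approximation in $n^{o(1)}$ space needs $\Omega(1/\varepsilon)$ passes~\cite{AN21}.

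Partitions into a fixed part and a spread part are standard in query-to-communication lifting~\cite{GLMWZ16,GPW17} and in extremal set theory~\cite{KZ24}. Fei, Minzer and Wang~\cite{FMW25} used such partitions for multi-pass lower bounds for maximum cut. The use of Markov's inequality for polynomials follows the polynomial method~\cite{NS94}.

\section{Preliminaries}

Our graphs are simple and bipartite, with sides $V_1,V_2$ of size $n$. We write $\mu(G)$ for the size of a maximum matching. The edges are permuted uniformly at random once, and every pass reads them in this order. Algorithms may be non-uniform and have free access to a random string.

All asymptotic notation refers to an integer $s\to\infty$, which will be an upper bound on $pS$. We will have $n=s^K$ for a constant $K$. The letter $C$ denotes a constant that may change from line to line. Constants and thresholds for $s$ never depend on the algorithm.

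\begin{fact}[Hypercontractivity; {\cite[Chapter 10]{OD14}}]\label{fact:hyper}
For every distribution $\pi$ on a finite set there is $C$ with the following property. Let $g$ be a function of independent samples from $\pi$ that is a sum of functions of at most $2d$ samples each. Then $\|g\|_\beta\le (C\beta)^d\|g\|_2$ for all $\beta\ge2$.
\end{fact}

\begin{fact}[Markov's inequality for polynomials; see \cite{NS94}]\label{fact:markov}
A real polynomial $f$ of degree at most $D$ satisfies $\max_{[0,1]}|f'|\le 2D^2\max_{[0,1]}|f|$.
\end{fact}

We call a nonnegative random variable $N$ \emph{light} if, for every constant $\Gamma\ge1$, we have $\E[\Gamma^N]\le2$ for all large $s$. By H\"older's inequality, a sum of constantly many light variables is light. Suppose that $N$ counts events in a sequence, and the $i$-th event has probability at most $p_i$ given the past. Then $\E[\Gamma^N]\le\exp(\Gamma\sum_ip_i)$, so $N$ is light if $\sum_ip_i=o(1)$.

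A random set $X$ is \emph{$\kappa$-spread} if $\Pr[Y\subseteq X]\le\kappa^{|Y|}$ for every set $Y$. The next lemma is standard (cf.~\cite{GPW17,KZ24}).

\begin{lemma}\label{lem:spread}
Let $X$ be a $\kappa$-spread finite set on a finite probability space, where $0<\kappa\le1/2$. Let $A$ be an event and let $c>0$. Then $A$ can be partitioned, according to the value of $X$, into a \emph{remainder} of probability at most $2^{-c}$ and \emph{parts} of probability at least $\kappa^c$ each. Every part has a \emph{core} $Y$ with $|Y|\le c$ such that, conditioned on the part, $Y\subseteq X$ and $X\setminus Y$ is $2\kappa$-spread.
\end{lemma}
\begin{proof}
Start with $A'=A$. While $\Pr[A']>2^{-c}$, choose an inclusion-maximal $Y$ with $\Pr[Y\subseteq X\mid A']\ge(2\kappa)^{|Y|}$; the empty set satisfies this inequality. Make $A'\cap\{Y\subseteq X\}$ a part and remove it from $A'$. Maximality gives the spread condition. The part has probability more than $2^{-c}(2\kappa)^{|Y|}$ and at most $\kappa^{|Y|}$. Hence $|Y|\le c$, and the probability is at least $\kappa^c$.
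\end{proof}

\section{Hard Instances for the Size of Maximum Matching}

Fix an odd integer $q\ge3$ and $0<\xi<1$. We construct two distributions of streams whose matching sizes are about $2n/q$ and $4n/(q+1)$. We then show that their vertex pairs may be treated as independent samples.

\subsection{Labels and Tiers}

Let $T=\lceil2(q^2+2)/\xi\rceil$, $P=T^2+T$ and $\eta=1/(PT)$. Every vertex $v$ independently draws a uniform \emph{start time} $a(v)\in\{1,\dots,T^2\}$ and independent coordinates $x_1(v),\dots,x_P(v)$. Each coordinate is $0$ with probability $\eta$ and a uniform sign otherwise.

The label describes a walk on $\{0,\dots,q\}$ that is absorbed at both ends. We set $y_{a(v)}(v)=1$, and for $a(v)\le j\le P$,
\[
y_{j+1}(v)=\begin{cases}y_j(v)+x_j(v)&\text{if }0<y_j(v)<q,\\ y_j(v)&\text{otherwise.}\end{cases}
\]
A pair $(u,v)\in V_1\times V_2$ is \emph{$j$-compatible} if $a(u),a(v)\le j$ and $y_j(u)+y_j(v)=q$. This depends only on the start times and on the coordinates $1,\dots,j-1$.

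The remaining parameters are powers of $s$:
\[
\gamma_1=1,\quad \gamma_{j+1}=\gamma_j^3s^{-40},\quad \Delta=s^6/\gamma_P,\quad n=\Delta^{48},\quad m=\Delta n,\quad \nu_j=\frac{s}{\Delta\gamma_j}.
\]
Thus $n=s^K$, where $K=O(3^P)$ is a multiple of $4$, and $\nu_j\le s^{-5}$. Algorithm~\ref{alg:hard} generates a stream in which the tiers $J,\dots,P$ contain noise.

\begin{algorithm}[ht]
\caption{Generating a hard stream}\label{alg:hard}
\begin{algorithmic}[1]
\Procedure{HardStream}{$J$}
\State draw the labels of all vertices
\For{$t=1$ to $m$}
\State draw $(u,v)\in V_1\times V_2$ uniformly among the pairs not drawn before
\State draw a tier $j$, where each $j\in\{2,\dots,P\}$ has probability $\gamma_j$, and $j=1$ otherwise
\State if $j\ge J$, declare the step \emph{noisy} with probability $\nu_j$
\If{the step is noisy}
\State draw independent uniform signs $b_j,\dots,b_P$
\Else
\State draw independent signs $b_j,\dots,b_P$ with $\E[b_i]=x_i(u)x_i(v)$
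\EndIf
\If{$(u,v)$ is $j$-compatible and $b_j=\dots=b_P=-1$}
\State output the edge $(u,v)$
\EndIf
\EndFor
\EndProcedure
\end{algorithmic}
\end{algorithm}

The resulting graph is simple. The steps are exchangeable, so given the graph, the order of its edges is uniform.

\begin{lemma}\label{lem:gap}
With probability $1-o(1)$, the graph satisfies $\mu\le(2/q+\xi)n$ if $J=P+1$, and $\mu\ge(4/(q+1)-\xi)n$ if $J=1$.
\end{lemma}
\begin{proof}
Call a vertex \emph{plain} if it has no zero coordinate. This has probability at least $1-1/T$, and the walk of a plain vertex is a simple random walk. A simple random walk from $1$ reaches $y\le q$ before $0$ with probability $1/y$. Its expected absorption time is $q-1$, so it is absorbed within $T$ steps except with probability $q/T$.

\textbf{(I) $J=P+1$.} Consider an edge $(u,v)$ of tier $j$ between plain vertices. Then $x_i(u)=-x_i(v)$ for all $i\ge j$, and so $y_{P+1}(u)+y_{P+1}(v)=q$. Hence the vertices that are not plain or have $y_{P+1}>0$ form a vertex cover. Each vertex belongs to it independently with probability at most $1/q+(q+1)/T$. The bound follows from Chernoff's inequality.

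\textbf{(II) $J=1$.} The \emph{peak} of a walk is the largest value in $\{1,\dots,q-1\}$ that it visits. A simple random walk run until absorption has peak $y$ with probability $\omega_y$, where $\omega_y=\frac1{y(y+1)}$ for $y<q-1$ and $\omega_{q-1}=\frac1{q-1}$. Since $\omega_y\le\omega_{q-y}$ for $y>q/2$,
\[
\sum_{y=1}^{q-1}\min\{\omega_y,\omega_{q-y}\}=2\sum_{y>q/2}\omega_y=\frac4{q+1}.
\]
For $T\le j\le T^2$, let class $(y,j)$ consist of the plain vertices whose walk is absorbed within $T$ steps, has peak $y$, and first visits $y$ at time $j$. For every trajectory with the first two properties, exactly one start time gives the third. So the class has probability at least $(1-1/T)(\omega_y-q/T)/T^2$. The classes are disjoint, and all pairs between class $(y,j)$ in $V_1$ and class $(q-y,j)$ in $V_2$ are $j$-compatible.

Call a step \emph{$j$-free} if it has tier $j$, is noisy, and all its signs are $-1$. This is independent of the pairs and the labels, and has probability $\Omega(s/\Delta)$. With probability $1-o(1)$ there are $\Omega(sn)$ such steps for each $j$. Fix subsets of $V_1$ and $V_2$ of size at least $s^{-1/4}n$ each. The probability that no $j$-free step draws a pair between them is then $\exp(-\Omega(\sqrt s\,n))$. By a union bound over $4^n$ choices, with probability $1-o(1)$ a maximal matching between any two classes paired as above covers all but $o(n)$ vertices of the smaller class. Summing over $y$ and $j$,
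\[
\mu\ge\Big((1-1/T)^2\Big(\frac4{q+1}-\frac{q^2}T\Big)-o(1)\Big)n\ge\Big(\frac4{q+1}-\xi\Big)n.\qedhere
\]
\end{proof}

\subsection{Sampling Pairs with Replacement}

The next lemma is a weak form of the streaming switching lemma~\cite{JT19,Din20}. We include a proof for completeness.

\begin{lemma}\label{lem:switch}
Consider a deterministic algorithm with $pS\le s$ that reads $m$ pairs from $V_1\times V_2$, and whose transitions may depend on the position. Its acceptance probabilities under uniform sampling with and without replacement differ by $o(1)$.
\end{lemma}
\begin{proof}
Let $N=n^2$, and split the sequence into groups of $r=\sqrt n$ pairs. In the $i$-th hybrid, the first $i$ groups are drawn without replacement and all later pairs independently. To compare hybrids $i-1$ and $i$, fix the pairs after group $i$ and work in hybrid $i-1$. Let $X$ be group $i$, and let $Y$ be the sequence before it. Let $I$ be the number of entries of $X$ that occur in $Y$. It is binomial with mean $\bar I\le rm/N\le1/2$. Conditioning on $I=0$ gives hybrid $i$ up to total variation distance $r^2/N$.

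Let $\calT$ consist of the output and the memory states at both ends of group $i$ in all passes. It has at most $2s+1$ bits, and $X$ and $Y$ are independent given $\calT$. Every group up to the $i$-th has entropy at least $r\ln N-1$, and thus at least $r\ln N-3s$ given $\calT$. Let $d_t$ be the total variation distance of the $t$-th pair, given $\calT$, from uniform. By subadditivity of entropy and Pinsker's inequality, the average of $\E[d_t]$ over any such group is at most $2\sqrt{s/r}$.

Given $\calT$, an entry $t$ of $X$ equals an entry $t'$ of $Y$ with probability at least $(1-d_t-d_{t'})/N$. To see this, truncate both distributions at $1/N$. Hence, if $A$ is acceptance or rejection, then $\E[I\one_A]\ge\bar I(\Pr[A]-4\sqrt{s/r})$. Using $1-I\le\one_{I=0}\le1-I+\binom I2$, we get
\[
\Pr[A\mid I=0]\le\frac{\Pr[A]-\E[I\one_A]+\bar I^2/2}{1-\bar I}\le\Pr[A]+8\bar I\sqrt{s/r}+\bar I^2.
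\]
The total error over the $m/r$ hybrids is at most $\Delta n^{-1/2}+8\Delta^2\sqrt s\,n^{-1/4}+\Delta^3n^{-1/2}=o(1)$.
\end{proof}

\section{Insensitivity to Noise}

We now isolate what happens when noise is added to a single tier. Fix constants $k\ge1$ and $0<\eta\le1/2$. Let $\pi$ be the distribution on $\{-1,0,1\}^k$ whose coordinates are independent, equal to $0$ with probability $\eta$, and uniform signs otherwise. Every vertex $v$ has an independent hidden label $z_v\sim\pi$. For $e=(u,v,b)\in V_1\times V_2\times\{\pm1\}^k$, put
\[
\varphi_e(z)=\prod_{i=1}^k(1+b_iz_{u,i}z_{v,i})-1=\sum_{\emptyset\ne I\subseteq[k]}\ \prod_{i\in I}b_iz_{u,i}z_{v,i}.
\]
We use the following properties. The last one holds because the monomials $\prod_{i\in I}z_{v,i}$ are orthogonal and have squared norms $(1-\eta)^{|I|}$.
\begin{enumerate}[label=(K\arabic*)]
\item We have $0\le1+\varphi_e\le2^k$ and $\sum_b\varphi_{(u,v,b)}=0$.
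\item If one of $z_u,z_v$ is fixed, then $\varphi_e$ has mean zero over the other.
\item As a kernel in $(z_u,z_v)$, the function $\varphi_e$ defines an operator on $L^2(\pi)$ of norm $\rho:=1-\eta$.
\end{enumerate}

\begin{definition}
A \emph{probe stream} is a finite sequence of steps. Each step $t$ is designated in advance as a \emph{hint}, or as a \emph{probe} of \emph{strength} $\lambda_t\in[0,1]$. Given $z$, the steps are independent, and each draws a uniform pair $(u,v)\in V_1\times V_2$. A hint shows $(u,v,z_u,z_v)$. A probe shows $e=(u,v,b)$, where $b$ is drawn with probability $2^{-k}(1+\lambda_t\varphi_e(z))$.
\end{definition}

\begin{theorem}\label{thm:noise}
Fix $k$, $\eta$ and a multiple $K$ of $4$. Let $s$ be large, let $n=s^K$, and let $\Lambda$ be a positive integer with $\Lambda s^8\le n^{1/16}$. Consider a probe stream and an interval $\calE$ of $\Lambda n$ steps, the \emph{epoch}, that contains at most $n/(\Lambda^2s^{21})$ hints. Give a fixed subset of the probes in $\calE$ a common strength $\lambda$, and fix all other strengths.

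Let $f(\lambda)$ be the acceptance probability of a deterministic $p$-pass algorithm with $S$ bits of memory, where $pS\le s$ and the transitions may depend on the position. Then some polynomial of degree at most $s^2$ is within $\Lambda s^8n^{-1/16}$ of $f$ on $[0,1]$. Consequently, for all $\nu\in[0,1]$,
\[
|f(1)-f(1-\nu)|\le4s^4\nu+2\Lambda s^8n^{-1/16}.
\]
\end{theorem}

The point is that the degree does not grow with the length $\Lambda n$ of the epoch. The stream outside the epoch is unrestricted and may contain any number of hints. We first derive our main results, and prove the theorem in Section~\ref{sec:proof}.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:mis}]
We claim that an algorithm with $pS\le s$ distinguishes \textsc{HardStream}$(P+1)$ from \textsc{HardStream}$(1)$ with advantage $o(1)$. By averaging, we may fix its random string.

Implement the choices in each step of Algorithm~\ref{alg:hard}, other than the pair, by independent uniform reals, which we call coins. If the labels and all coins are fixed, we obtain a deterministic algorithm that reads the $m$ pairs. By Lemma~\ref{lem:switch}, we may therefore assume that the pairs are drawn with replacement. Since $P$ is constant, it remains to compare $J=j+1$ with $J=j$ for each $j\le P$.

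Fix the tiers of all steps, all start times, and the coordinates $1,\dots,j-1$ of all labels. Let $z_v=(x_j(v),\dots,x_P(v))$ and $k=P-j+1$. The edge stream can then be produced from a probe stream as follows.
\begin{itemize}
\item A step of tier $i<j$ is a probe of strength $1$. The probe supplies $b_j,\dots,b_P$. Compatibility and the signs $b_i,\dots,b_{j-1}$ are computed from the fixed data and from coins.
\item A step of tier $j$ is a probe of strength $1$ if $J=j+1$, and of strength $1-\nu_j$ if $J=j$. Compatibility is computed from the fixed data.
\item A step of tier $i>j$ is a hint. Both labels are then known, and the step is carried out with coins.
\end{itemize}
After fixing the coins used here, we have one deterministic algorithm on probe streams, and it does not depend on $J$.

Let $\Lambda=s^6/\gamma_j$, so that $\Lambda s^8\le\Delta^3=n^{1/16}$. Split the steps into $\Delta/\Lambda$ epochs. For $j<P$, the expected number of hints in an epoch is at most $2\gamma_{j+1}\Lambda n=2n/(\Lambda^2s^{22})$, and for $j=P$ there are none. By Chernoff's inequality, with probability $1-o(1)$ over the tiers, every epoch satisfies the hypothesis of Theorem~\ref{thm:noise}. Now lower the strength of the tier $j$ probes one epoch at a time. The acceptance probability changes by at most
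\[
\frac\Delta\Lambda\big(4s^4\nu_j+2\Lambda s^8n^{-1/16}\big)=\frac4s+\frac{2s^8}{\Delta^2}=o(1).
\]
This proves the claim.

For Theorem~\ref{thm:main}, take the smallest odd $q\ge4/\varepsilon$ and $\xi=\varepsilon/(4q)$. Then $4/(q+1)-\xi>(2-\varepsilon)(2/q+\xi)$. By Lemma~\ref{lem:gap}, a $(2-\varepsilon)$-approximation distinguishes the two distributions with advantage $1/3-o(1)$. Hence $pS>s=n^{1/K}$. By K\H{o}nig's theorem, a minimum vertex cover has size $\mu$ and a maximum independent set has size $2n-\mu$. For $q=3$, the latter is at least $(4/3-\xi)n$ in one case and at most $(1+\xi)n$ in the other. This gives Theorem~\ref{thm:mis}. For general $n$, take $s=\lfloor n^{1/K}\rfloor$ and add $o(n)$ isolated vertices.
\end{proof}

\section{Proof of Theorem~\ref{thm:noise}}\label{sec:proof}

We call a quantity \emph{negligible} if it is at most $2^{-\Omega(s^2)}$. It stays negligible under square roots and under multiplication by $2^{O(s)}n^{O(1)}$.

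A \emph{state} is a $p$-tuple of memory contents, one for each pass, so there are at most $2^s$ states. A step acts on a state by acting on each of its $p$ entries. For an interval of steps, we write $\sigma\to\sigma'$ if the interval takes the state $\sigma$ to the state $\sigma'$.

From now on, probabilities refer to the \emph{reference measure}. Under it, labels and hints are as in the probe stream, but every probe shows an independent uniform triple $e$. Each triple has probability $\kappa:=2^{-k}n^{-2}$. We write $\Ep$ for the expectation over the probes only. Given the hints and probes of an interval, the labels of the vertices not hinted there are independent with distribution $\pi$.

We identify a probe with the pair $(t,e)$ of its position and its triple, and we also view it as an edge. For a set $Y$ of probes, let
\[
\varphi_Y=\prod_{(t,e)\in Y}\varphi_e,\qquad\lambda_Y=\prod_{(t,e)\in Y}\lambda_t,\qquad w_Y=\prod_{(t,e)\in Y}(1+\lambda_t\varphi_e)=\sum_{Y'\subseteq Y}\lambda_{Y'}\varphi_{Y'}.
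\]
For an interval $W$, let $\all_W$ be its set of probes and $U_W$ its set of hinted vertices. Given $z$ and the hints, the true transition matrix of $W$ is
\[
Q_W[\sigma,\sigma']=\Ep\big[\one_{\sigma\to\sigma'}\,w_{\all_W}\big].
\]
It is stochastic, and it is multiplicative over consecutive intervals. We will replace $\all_\calE$ by a small set of probes and then truncate the expansion of $w$.

\subsection{Windows and Kept Probes}

For $0\le\ell\le K-8$, partition the epoch into consecutive intervals of $s^\ell$ steps. These are the \emph{windows} of level $\ell$. A window of level $\ell\ge1$ has $s$ children of level $\ell-1$. Windows of length $n^{1/4}$ are called \emph{base windows}, and windows of length $n/s^8$ are called \emph{blocks}. We regard $\calE$ as the \emph{root} window. Its children are the $L:=\Lambda s^8$ blocks. In this notation, $L\le n^{1/16}$ and the epoch has at most $n/(L^2s^5)$ hints.

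Let $X$ be a set of probes in $W$. A member of $X$ is \emph{entangled} if it shares a vertex with another member of $X$ or has an endpoint in $U_W$. Let $\ent_W(X)$ be the number of entangled members.

Let $W$ be a non-root window. Fix its incoming state and the contents of its hints. We partition the outcomes of its probes into \emph{cells} and a \emph{discarded} set, and we define a \emph{kept set} $F_W\subseteq\all_W$. At level $0$, every outcome is a cell and $F_W=\all_W$. At higher levels we proceed as follows.
\begin{itemize}
\item Step 1: Apply the construction to each child, with the state in which that child is entered. Let $X_W$ be the union of the kept sets of the children. It is $\kappa$-spread because $X_W\subseteq\all_W$.
\item Step 2: Discard an outcome if some child discards it, or if $\ent_W(X_W)>s^2$.
\item Step 3: Group the other outcomes by the outgoing state and the set of entangled members of $X_W$. Apply Lemma~\ref{lem:spread} with $c=s^3$ to $X_W$ and each group.
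\item Step 4: Discard the remainders. The parts are the cells, and on a cell, $F_W$ is its core. On discarded outcomes, $F_W=\emptyset$.
\end{itemize}
For the root we only carry out Step 1, which defines $X_\calE$.

We always have $|F_W|\le s^3$, and $F_W\subseteq X_W$ above level $0$. The construction does not depend on the strengths. It depends on $z$ only through the hints in $W$.

\begin{lemma}\label{lem:cells}
Let $\calC$ be a cell of a window $W$ of level $\ell\ge1$. Then $\Pr[\calC]\ge\kappa^{s^3}$, and $F_W$ and the outgoing state are constant on $\calC$. Moreover, conditioned on $\calC$,
\begin{enumerate}[label=(\alph*)]
\item $X_W\setminus F_W$ is a $2\kappa$-spread matching of size at most $s^4$ that avoids $U_W$, and
\item $\all_W\setminus F_W$ is $2\ell\kappa$-spread.
\end{enumerate}
\end{lemma}
\begin{proof}
The entangled probes are the same throughout $\calC$. Since $X_W\setminus F_W$ is $2\kappa$-spread and $2\kappa<1$, they belong to the core. So everything except (b) follows from Lemma~\ref{lem:spread}.

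We prove (b) by induction, noting that $\all_W\setminus F_W=\emptyset$ at level $0$. A \emph{box} is a product of cells of the children, each taken for the state in which the previous one ends. The set $X_W$ and the outgoing state are constant on a box, so $\calC$ is a disjoint union of boxes. On a box the children are independent, so $\all_W\setminus X_W$ is $2(\ell-1)\kappa$-spread there. Summing over the value $Y_1$ of $Y\cap X_W$ gives
\[
\Pr[Y\subseteq\all_W\setminus F_W\mid\calC]\le\sum_{Y_1\subseteq Y}(2\kappa)^{|Y_1|}\big(2(\ell-1)\kappa\big)^{|Y\setminus Y_1|}=(2\ell\kappa)^{|Y|}.\qedhere
\]
\end{proof}

\subsection{Bounding the Number of Coincidences}

The \emph{cycle rank} of a multigraph is its number of edges, minus its number of vertices, plus its number of components. For a multigraph $G$ and a vertex set $U$, let $Z(G,U)$ be the cycle rank after all vertices of $U$ are identified.

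\begin{lemma}\label{lem:light}
Fix $z$ and an incoming state. The following variables are light, over the choice of the hints and the probes.
\begin{enumerate}[label=(\alph*)]
\item $\ent_W(X_W)$, for any non-root window $W$ of level at least $1$.
\item $Z(X_\calE\uplus X'_\calE,U_\calE)$, where $X_\calE$ and $X'_\calE$ come from two runs of the epoch with the same hints and independent probes, and $\uplus$ is the union as multigraphs.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W^*$ be $W$ in case (a) and $\calE$ in case (b). We first mark the hinted vertices that the algorithm may remember, and show that kept probes rarely meet the others. We then count the remaining coincidences in the order of the stream.

\textbf{Marked vertices.} Let $W'\subseteq W^*$ be a window with children $W_1,\dots,W_B$, so that $B\in\{s,L\}$. Let $h_i$ be the number of hints in $W_i$. For a fixed incoming state of $W_i$, regard all its steps as random. Then $U_{W_i}$ is $(h_i/n)$-spread. Apply Lemma~\ref{lem:spread} with $c=Bs^4$ to $U_{W_i}$ and to each event that fixes $F_{W_i}$ and the outgoing state. (If $h_i=0$, each event is one part with an empty core.) There are $2^{O(s^3\log n)}$ such events. The set $H_{W_i}$ of \emph{marked} vertices is the core of the part that contains the outcome. It is empty on a remainder.

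Call a vertex \emph{blind at $W'$} if it is an endpoint of a probe in $X_{W'}$ and lies in $U_{W_i}\setminus H_{W_i}$ for some $i$. Let $N_{W'}\le2Bs^3$ be the number of such vertices, and let $h=\sum_ih_i$.

Fix the incoming state of $W'$, and condition on a sequence of parts of its children. This determines $X_{W'}$. The sets $U_{W_i}\setminus H_{W_i}$ are then independent and $(2h_i/n)$-spread, so their union is $(2h/n)$-spread. Expanding $\Gamma^{N_{W'}}$ over the subsets of the blind vertices bounds its conditional expectation by $(1+2\Gamma h/n)^{2Bs^3}$. Adding the outcomes in which some child falls into a remainder, we obtain
\[
\E[\Gamma^{N_{W'}}]\le e^{4\Gamma Bs^3h/n}+B\cdot2^{O(s^3\log n)-Bs^4}\,\Gamma^{2Bs^3}\le\exp\big(4\Gamma Bs^3h/n+2^{-s^4}\big).
\]
This holds for every incoming state, so the bounds multiply over the windows of one level. In case (a), $B=s$ and there are at most $n/s^8$ hints. In case (b), $B\le L$ and there are at most $n/(L^2s^5)$ hints. In both cases the product is $1+o(1)$. There are constantly many levels. Hence the number $N$ of vertices that are blind at some window inside $W^*$ is light.

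\textbf{Followed vertices.} For a step $t\in W^*$, consider the windows inside $W^*$ that are earlier siblings of a window containing $t$. Let $\Pi_t$ consist of their marked vertices and the endpoints of their kept probes. The set $\Pi_t$ is determined by the steps before $t$. In case (a) its size is at most $Ks(s^5+2s^3)\le s^7$. In case (b) it is at most $s^7+L(Ls^4+2s^3)\le2L^2s^4$. For steps $t'<t$ in $W^*$, we claim the following.
\begin{enumerate}[label=(\roman*)]
\item If $t'$ is a probe in $X_{W^*}$, then both its endpoints are in $\Pi_t$.
\item If $t'$ is a hint, $t$ is a probe in $X_{W^*}$, and they share a vertex $v$, then $v\in\Pi_t$ or $v$ is blind.
\end{enumerate}
Indeed, let $W'$ be the smallest window containing both steps, and let $W_i$ be its child containing $t'$. A probe of $X_{W^*}$ is kept in every window strictly inside $W^*$ that contains it. In (i), the probe $t'$ therefore belongs to $F_{W_i}$. In (ii), the probe $t$ belongs to $X_{W'}$, so either $v\in H_{W_i}$ or $v$ is blind at $W'$.

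\textbf{Proof of (a).} Call step $t$ a \emph{hit} if it has an endpoint in $\Pi_t$. Given the past, this has probability at most $s^7/n$. There are at most $n/s^8$ steps, so the number of hits is light.

Consider a probe of $X_W$ that is entangled through its endpoint $v$ and is not itself a hit. By (i), it is the first probe of $X_W$ at $v$. If $v$ lies in a later hint or a later probe of $X_W$, then that step is a hit by (i). Otherwise $v$ lies in an earlier hint, and it is blind by (ii). So $\ent_W(X_W)$ is at most $N$ plus three times the number of hits.

\textbf{Proof of (b).} Reveal the two runs together, step by step, with the probe of the first run before that of the second. Let $\Pi^*$ be the union of the current sets $\Pi_t$ of both runs. For a probe of the second run, also add the endpoints of the probe just revealed. Then $|\Pi^*|\le5L^2s^4$. Let $N_1$ count the hints with an endpoint in $\Pi^*$, and let $N_2$ count the probes with both endpoints in $\Pi^*$. The corresponding conditional probabilities sum to at most
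\[
\frac n{L^2s^5}\cdot\frac{5L^2s^4}n=o(1)\qquad\text{and}\qquad2\Lambda n\Big(\frac{5L^2s^4}n\Big)^2=\frac{50L^5}n=o(1).
\]
So $N_1$ and $N_2$ are light.

Now insert the hints and the edges of $X_\calE\uplus X'_\calE$ in this order, and track $Z$. A hint increases $Z$ by at most the number of its endpoints that lie in earlier edges. By (i), hints contribute at most $2N_1$ in total. An edge increases $Z$ by at most one, and only if each of its endpoints lies in an earlier edge or an earlier hint. If such an endpoint is not in $\Pi^*$, then by (i) and (ii) it is blind in the run of this edge, and the edge is the first one at that vertex. Hence $Z\le2N_1+N_2+N+N'$, where $N$ and $N'$ count the blind vertices of the two runs.
\end{proof}

\subsection{Dropping the Other Probes}

For a base window $W$, let $A_W=\all_W$. For a longer non-root window, let $A_W=X_W$. The next lemma allows us to replace $A_W$ by $F_W$. Shorter windows are too numerous for us to pay an error in each of them. They serve only to make the kept sets nested, as Lemma~\ref{lem:light} requires.

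\begin{lemma}\label{lem:drop}
Let $W$ be a non-root window of length $r\ge n^{1/4}$, and let $\alpha_W=s^7r^{3/4}/n$. Fix its hints, an incoming state and a cell $\calC$. With probability at least $1-2^{-s^4}$ over the labels outside $U_W$,
\[
e^{-\alpha_W}\le\Ep[w_{A_W\setminus F_W}\mid\calC]\le e^{\alpha_W}.
\]
\end{lemma}
\begin{proof}
Let $\theta(Y)=\Pr[Y\subseteq A_W\setminus F_W\mid\calC]$. The expectation equals $1+\sum_{d=1}^rg_d$, where
\[
g_d=\sum_{|Y|=d}\theta(Y)\lambda_Y\varphi_Y.
\]
All norms and expectations below are over the labels outside $U_W$. A random variable exceeds twice its $s^4$-norm with probability at most $2^{-s^4}$. By Fact~\ref{fact:hyper}, it is thus enough to prove
\begin{equation}\label{eq:goal}
\sum_{d\ge1}(Cs^4)^d\|g_d\|_2=o(\alpha_W).
\end{equation}
For $|Y|=|Y'|=d$ we have $|\E[\varphi_Y\varphi_{Y'}]|\le4^{kd}$. By (K2), this expectation vanishes if some vertex outside $U_W$ has degree one in $Y\uplus Y'$.

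\textbf{(I) $r>n^{1/4}$.} By Lemma~\ref{lem:cells}(a), only matchings that avoid $U_W$ contribute. So $Y$ and $Y'$ must have the same vertex set. Given $Y$, there are at most $d!\,(2^kr)^d$ such $Y'$, each with $\theta(Y')\le(2\kappa)^d$. Also $\sum_{|Y|=d}\theta(Y)\le s^{4d}/d!$. Therefore $\|g_d\|_2^2\le(Crs^4/n^2)^d$, and the sum in \eqref{eq:goal} is $O(s^6\sqrt r/n)$.

\textbf{(II) $r=n^{1/4}$.} By Lemma~\ref{lem:cells}(b), $\theta(Y)\le(C\kappa)^{|Y|}$. There are at most $r^{2d}$ choices of positions for $Y$ and $Y'$. Hence $\|g_d\|_2^2$ is at most $(Cr)^{2d}$ times the probability that $2d$ independent uniform pairs leave no vertex outside $U_W$ with degree one.

Reveal the $4d$ endpoints one at a time. On this event they include at most $2d$ distinct vertices outside $U_W$. So at least $2d$ of them lie in $U_W$ or repeat an earlier endpoint. Each does so with conditional probability at most $3r/n$. The probability is thus at most $2^{4d}(3r/n)^{2d}$, and
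\[
\|g_d\|_2\le(Cr^2/n)^d=(C/\sqrt n)^d.
\]
The terms with $d\ge2$ contribute $O(s^8/n)=o(\alpha_W)$ to \eqref{eq:goal}.

For $d=1$ we need cancellation. Let $t$ range over the positions of the probes outside $F_W$, and let $a_t(e)=\theta(\{(t,e)\})-\kappa$. Then $|a_t(e)|\le C\kappa$, and by (K1),
\[
g_1=\sum_t\lambda_t\sum_ea_t(e)\varphi_e.
\]
Split the inner sum by the number of endpoints of $e$ in $U_W$.
\begin{itemize}
\item Terms with no such endpoint are orthogonal for distinct pairs $(u,v)$. Their sum has squared norm at most $C\sum_ea_t(e)^2\le C\kappa\|a_t\|_1$.
\item Terms with one such endpoint are grouped by the other endpoint. This gives at most $2n$ orthogonal functions, each bounded by $Cr\kappa$.
\item Terms with two such endpoints sum to at most $Cr^2\kappa$ in absolute value.
\end{itemize}
Summed over $t$, the last two kinds have norm $O(r^2n^{-3/2}+r^3n^{-2})=O(1/n)$.

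The probes are independent and uniform before we condition on $\calC$. So subadditivity of entropy and Pinsker's inequality give $\sum_t\|a_t\|_1^2\le2\ln(1/\Pr[\calC])\le s^4$. By H\"older's inequality, $\sum_t\|a_t\|_1^{1/2}\le sr^{3/4}$. Hence $\|g_1\|_2=O(sr^{3/4}/n)$, and \eqref{eq:goal} follows.
\end{proof}

For a non-root window $W$, define
\[
R_W[\sigma,\sigma']=\Ep\big[\one_{\sigma\to\sigma'}\,\one_{\text{not discarded}}\,w_{F_W}\big].
\]
Let $R_\calE$ be the product of these matrices over the blocks, in stream order. Thus
\begin{equation}\label{eq:root}
R_\calE[\sigma,\sigma']=\Ep\big[\one_{\sigma\to\sigma'}\,\one_{\text{no block discards}}\,w_{X_\calE}\big].
\end{equation}
Let $\alpha$ be the sum of $\alpha_W$ over all non-root windows of length at least $n^{1/4}$. Then
\[
\alpha\le\sum_{\ell\ge K/4}\Lambda s^7s^{-\ell/4}\le2\Lambda s^7n^{-1/16}=o(1).
\]

\begin{lemma}\label{lem:matrix}
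Fix the strengths. Except with negligible probability over $z$ and the hints, all states $\sigma,\sigma'$ satisfy
\[
|Q_\calE[\sigma,\sigma']-R_\calE[\sigma,\sigma']|\le2\alpha\,Q_\calE[\sigma,\sigma']+2^{-\Omega(s^2)}.
\]
\end{lemma}
\begin{proof}
We first bound the discarded outcomes. For any $z$, non-root window and incoming state, the test $\ent_W(X_W)>s^2$ succeeds with probability at most $2\cdot2^{-s^2}$, by Lemma~\ref{lem:light}(a). Step 3 forms at most $2^sn^{O(s^2)}$ groups, and each remainder has probability at most $2^{-s^3}$. By a union bound over its subwindows, a window discards its outcome with negligible probability.

Let $W$ be a non-root window of length $r\ge n^{1/4}$. We claim that $\ent_W(A_W)$ is light. Above the base level this is Lemma~\ref{lem:light}(a). In a base window, $\ent_W(\all_W)$ is at most three times the number of steps that share a vertex with an earlier step. The conditional probabilities of these events sum to at most $2r^2/n=o(1)$.

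Average $w_{A_W}$ over the labels outside $U_W$. Each probe that is not entangled contributes a factor $1$, so the average is at most $2^{k\,\ent_W(A_W)}$. By Cauchy--Schwarz, $\E[\one_{\text{discarded}}\,w_{A_W}]$ is negligible. By Markov's inequality and a union bound, there is a negligible $\beta$ such that, except with negligible probability,
\[
\Ep[\one_{\text{discarded}}\,w_{A_W}]\le\beta
\]
for all these windows and all incoming states. Each window and state has at most $\kappa^{-s^3}=2^{o(s^4)}$ cells. So we may also assume that the conclusion of Lemma~\ref{lem:drop} holds for all cells.

Let $M_W=Q_W$ for a base window. For a longer window, let $M_W$ be the product of the matrices $R$ of its children. In both cases $M_W[\sigma,\sigma']$ equals
\[
\sum_{\calC}\Pr[\calC]\;w_{F_W}\;\Ep[w_{A_W\setminus F_W}\mid\calC]
\]
plus a term in $[0,\beta]$, where the sum is over the cells that lead from $\sigma$ to $\sigma'$. Hence, entrywise,
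\[
e^{-\alpha_W}R_W\le M_W\le e^{\alpha_W}R_W+\beta.
\]
Write $Q_\calE$ as the product of $Q_W$ over the base windows. Replace $M_W$ by $R_W$ one window at a time, from the bottom up, until the product is $R_\calE$. By the left inequality, every partial product that occurs is at most $e^\alpha\le2$ times a stochastic matrix. So each replacement costs a factor $e^{\pm\alpha_W}$ and an additive error of $O(2^s\beta)$ per entry. It follows that $e^{-\alpha}R_\calE\le Q_\calE\le e^\alpha R_\calE+2^{-\Omega(s^2)}$, which implies the lemma.
\end{proof}

\subsection{Truncating the Polynomial}

The following lemma is the reason why labels have zero coordinates.

\begin{lemma}\label{lem:decay}
Let $G$ be a multigraph of probes. Fix the labels on a vertex set $U$, and draw the others independently from $\pi$. Then for every $D\ge0$,
\[
\sum_{Y\subseteq G,\ |Y|\ge D}\big|\E[\varphi_Y]\big|\le C^{Z(G,U)}\rho^D.
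\]
\end{lemma}
\begin{proof}
Write $Z=Z(G,U)$. Repeatedly delete vertices outside $U$ that have degree at most one. By (K2), every $Y$ with $\E[\varphi_Y]\ne0$ lies in the remaining graph. Call a remaining vertex a \emph{junction} if it is in $U$ or has degree at least three. In each cycle component without a junction, declare one vertex to be a junction. The edges now split into \emph{threads}, which are paths, possibly closed, that meet junctions exactly at their ends.

There are at most $3Z$ threads. To see this, identify the vertices of $U$ and consider one component. If it has a declared junction, it has one thread and cycle rank one. Otherwise, suppose that it has $a$ threads and $b$ junctions outside $U$. Then $3b\le2a$, so its cycle rank is at least $a-b\ge a/3$.

By (K2) again, every contributing $Y$ is a union of threads, so there are at most $2^{3Z}$ of them. Condition on the labels of the junctions. The threads are then independent. A thread with $\ell\ge2$ edges has expectation at most $2^k\cdot\rho^{\ell-2}\cdot2^k$ in absolute value, by (K1) for its end edges and (K3) for the others. Since $\rho\ge1/2$, every thread with $\ell\ge1$ edges contributes at most $4^{k+1}\rho^\ell$. Hence $|\E[\varphi_Y]|\le4^{3(k+1)Z}\rho^{|Y|}$.
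\end{proof}

We can now finish the proof of Theorem~\ref{thm:noise}. Expand $w_{X_\calE}=\sum_{Y\subseteq X_\calE}\lambda_Y\varphi_Y$ in \eqref{eq:root}. Let $R^{\ge D}$ be the part of $R_\calE$ that comes from sets with $|Y|\ge D$, and let $R^{<D}=R_\calE-R^{\ge D}$.

Write the square of $R^{\ge D}[\sigma,\sigma']$ as an expectation over two runs with the same hints and independent probes. The indicators and the sets $X_\calE,X'_\calE$ do not depend on the labels outside $U_\calE$, so we may average over those labels first. Lemmas~\ref{lem:decay} and~\ref{lem:light}(b) then give
\begin{equation}\label{eq:tail}
\E\big[R^{\ge D}[\sigma,\sigma']^2\big]\le\rho^{2D}\,\E\big[C^{Z(X_\calE\uplus X'_\calE,\,U_\calE)}\big]\le2\rho^{2D}.
\end{equation}

We return to the $p$ passes. Given $\sigma$ and $\sigma'$, run the algorithm on the steps outside $\calE$, and restart it after $\calE$ in the $i$-th pass with memory $\sigma'_i$. Let $c_{\sigma\sigma'}(z)\in[0,1]$ be the true probability, given $z$, that it enters $\calE$ with memory $\sigma_i$ in every pass $i$ and finally accepts. By induction on the passes, this event and the event $\sigma\to\sigma'$ on $\calE$ both occur exactly when $\sigma,\sigma'$ are the actual states at the ends of $\calE$ and the algorithm accepts. The two events are independent given $z$. Therefore
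\[
f(\lambda)=\E\sum_{\sigma,\sigma'}c_{\sigma\sigma'}(z)\,Q_\calE[\sigma,\sigma'].
\]
Define $\tilde f(\lambda)$ by the same formula, with $R^{<s^2}$ in place of $Q_\calE$. Neither the cells nor the numbers $c_{\sigma\sigma'}(z)$ depend on $\lambda$. So $\tilde f$ is a polynomial of degree less than $s^2$.

Fix $\lambda\in[0,1]$. By \eqref{eq:tail} with $D=s^2$, replacing $R^{<s^2}$ by $R_\calE$ changes the value negligibly. On the event of Lemma~\ref{lem:matrix}, replacing $R_\calE$ by $Q_\calE$ changes it by at most $2\alpha f(\lambda)$ plus a negligible amount. The complementary event contributes negligibly, by Cauchy--Schwarz, the bound $Q_\calE\le1$, and \eqref{eq:tail} with $D=0$. Hence
\[
|f(\lambda)-\tilde f(\lambda)|\le2\alpha+2^{-\Omega(s^2)}\le\Lambda s^8n^{-1/16}.
\]
In particular $|\tilde f|\le2$ on $[0,1]$, and Fact~\ref{fact:markov} gives $|\tilde f'|\le4s^4$ there. The bound on $|f(1)-f(1-\nu)|$ follows. \qed

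\section{Conclusions and Open Problems}

We have shown that in general graphs, random order does not allow $n^{o(1)}$ passes and $n^{o(1)}$ space to estimate the matching size within any constant factor below $2$. The accurate small-space estimates known for graphs of bounded average degree therefore do not extend even to bipartite graphs.

Our exponent $\delta$ is exponentially small in a power of $1/\varepsilon$, because the tier frequencies satisfy $\gamma_{j+1}\le\gamma_j^3$. A version of Theorem~\ref{thm:noise} that tolerates $n/s^{O(1)}$ hints per epoch would make the dependence polynomial. We also do not know whether the exponent tends to $1$ as the approximation factor tends to $1$. Finally, our proof uses that all passes see the same order. We leave open the model in which the edges are shuffled again before each pass.

\end{document}
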